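\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\renewcommand{\k}{\mathfrak{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newcommand{\tp}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

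\title{Jordan decomposition for quantum groups\\ and quantization of conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a simple complex Lie algebra and let $q$ be not a root of unity. We prove that every central reduction of the locally finite part of $U_q(\g)$ is induced, via a cyclotomic associator, from a central reduction of the classical enveloping algebra of a centralizer $\k\subset\g$. This reduces invariant ideals, Harish-Chandra modules, and complete reducibility of tensor products with finite dimensional modules to the same questions for $\k$. As an application, we quantize every conjugacy class, semi-simple or not, in all types and at every such $q$.
\end{abstract}
{\small \underline{AMS classification codes}: 17B37, 17B10, 17B35, 53D55.}

\section{Introduction}
Mudrov \cite{M1,M} reduced complete reducibility of a tensor product $V\tp Z$ of irreducible highest weight modules to non-degeneracy of a contravariant form, and he computed that form with the extremal projector. His motivation was quantization of conjugacy classes and their vector bundles. In the last example of \cite{M}, the even sphere, the modules $V\tp Z$ behave as if $V$ were restricted to $\mathfrak{so}(2n)$, although $U_q(\mathfrak{so}(2n+1))$ has no such quantum subgroup. This pattern was extended in \cite{M2} to semi-simple classes of classical groups and almost all $q$. Formal star products on semi-simple classes had been constructed in \cite{EE,EEM}. For Lie algebras, Losev \cite{Lo} quantized all adjoint orbits. We know of no such result for arbitrary conjugacy classes at a numerical value of $q$.

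In this paper we explain the pattern and extend it to all classes. Let $\Bc$ be the reflection equation algebra, that is, the locally finite part of the simply connected quantum group. Its central characters are points $x$ of the maximal torus, up to the Weyl group. We write $x=tq^{2\la}$, where $t$ has finite order and $\la$ is non-resonant, and let $K$ be the centralizer of $t$ in the simply connected group $G$. Our main result, Theorem \ref{main}, is an isomorphism of algebras
$$
\Bc/\m_x^n\Bc\;\simeq\;\mathrm{Ind}_K^G\bigl(U(\k)/\m_\la^nU(\k)\bigr),\qquad n\geqslant 1,
$$
where $\m_x$ and $\m_\la$ are maximal ideals of the centers. The product on the right is deformed by the connection matrix of an explicit differential equation. We call this isomorphism Jordan decomposition. It transfers invariant ideals and Harish-Chandra modules from $U(\k)$ to the quantum group.

The deformed product comes from the cyclotomic Knizhnik--Zamolodchikov (KZ) equation. That construction is due to Enriquez and Etingof \cite{EE,E} for formal $\hbar$; see \cite{DNTY} for involutions and numerical $\hbar$. The new point is that it recovers the quantum group itself, at every central character. We prove this by comparing determinants of two composition pairings. The degree count behind the comparison is modeled on the computation of Parthasarathy--Ranga Rao--Varadarajan determinants, cf. \cite{JL2}. For $t=1$, related comparisons with the classical theory were made in \cite{EK,AM,A}, under various restrictions on $q$ and on the weights. The principle that a block depends only on its integral roots goes back to Soergel \cite{So}.

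As a first application, we take an arbitrary irreducible highest weight module $Z$ and attach to it an irreducible $\k$-module $Z_\k$. For every finite dimensional $V$, the modules $V\tp Z$ and $V\tp Z_\k$ have the same lattice of submodules (Theorem \ref{lattice}). For the sphere, $Z_\k$ is the trivial module.

As a second application, we quantize every conjugacy class and each of its equivariant covers (Theorem \ref{orbit}). The resulting algebra has the classical multiplicities and is finitely generated over $\Bc$. It belongs to a meromorphic family that passes through the classical function algebra. This is an orbit method for quantum groups, with Losev's theorem as its classical input. One property is obtained only generically: our algebras are equivariantly prime for all $q$, but we exclude zero divisors only outside a countable set of parameters.

\section{Quantum groups and the reflection equation algebra}
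Let $G$ be a simply connected simple complex group with Lie algebra $\g$, maximal torus $T$, and Cartan subalgebra $\h$. Let $\Rm\supset\Rm^+\supset\Pi$ be the roots, positive roots and simple roots. Let $\Wc$ be the Weyl group, $P$ the weight lattice, $P_\Q=\Q\tp P$, and $\rho$ the half-sum of positive roots. Identify $\h$ with $\h^*$ by the invariant form such that $(\al,\al)=2$ for short roots. We write $|\la|^2=(\la,\la)$, also for complex $\la$.

Fix $\hbar\in\C\setminus\Q$ and set $q^z=e^{\pi i\hbar z}$ and $q_\al=q^{(\al,\al)/2}$. Every $q$ that is not a root of unity arises in this way. The value of $\mu\in P$ at $x\in T$ is denoted by $x^\mu$, and $q^{2\la}$ stands for $\exp(2\pi i\hbar\la)\in T$.

Let $\Cc$ be the category of finite dimensional $U_q(\g)$-modules with weights in $P$. Its simple objects are denoted by $V_\nu$, its braiding by $c$, and weight spaces by $V[\mu]$. The twist $\theta$ acts on a module of highest weight $\kappa$ by $q^{|\kappa+\rho|^2-|\rho|^2}$, and
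$\theta_{V\tp W}=c_{W,V}c_{V,W}(\theta_V\tp\theta_W)$.

Let $\Omega\in\g\tp\g$ be the inverse of the invariant form. The Drinfeld category $\Cc_\hbar$ consists of finite dimensional $G$-modules, with the KZ associator of $\hbar\Omega$ and the braiding $\mathrm{flip}\circ e^{\pi i\hbar\Omega}$. It also makes sense at $\hbar=0$. For all $\hbar\notin\Q$ there is a braided equivalence $\Cc\simeq\Cc_\hbar$ preserving highest weights, \cite{KL,NT}. We identify these two categories.

\subsection{The algebra $\Bc$}
By an algebra in $\Cc$ we mean a module algebra $\Ac$ that is a direct sum of objects of $\Cc$. Its free right modules $V\tp\Ac$, with equivariant $\Ac$-linear maps, form a left $\Cc$-module category. Conversely, let $M$ be an object of a $\Cc$-module category with action $\odot$. It defines an algebra $\underline{\End}(M)$ by
$$\Hom\bigl(V,\underline{\End}(M)\bigr)=\Hom(V\odot M,M),$$
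and $V\tp\underline{\End}(M)\mapsto V\odot M$ is a fully faithful module functor, \cite{Os}. We suppress associators in categorical formulas.

The reflection equation algebra $\Bc$ is generated by the entries of endomorphisms $\Kc_V$ of $V\tp\Bc$. They are natural in $V$ and subject to $\Kc_\C=1$ and
\begin{equation}\label{RE}
\Kc_{V\tp W}=c_{V,W}^{-1}(1_W\tp\Kc_V)\,c_{V,W}\,(1_V\tp\Kc_W).
\end{equation}
Thus a natural family $\Kc_{V,M}\in\End(V\odot M)$ satisfying these relations defines a homomorphism $\varphi\colon\Bc\to\underline{\End}(M)$. Equivalently, it defines a module functor $V\tp\Bc\mapsto V\odot M$. We call $\varphi$ a moment map if the family is also natural in $M$ and
\begin{equation}\label{moment}
\Kc_{V,W\odot M}=c_{W,V}(1_W\odot\Kc_{V,M})\,c_{V,W},
\end{equation}
cf. \cite{BBJ}. On a $U_q(\g)$-module $M$ with weights bounded from above, $\Bc$ acts by $\Kc_{V,M}=c_{M,V}c_{V,M}$. This identifies $\Bc$ with the locally finite part of the simply connected quantum group. We use the following standard facts, \cite{JL1,VY}.
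\begin{itemize}
\item[(a)] $\Bc=\bigoplus_\nu\Bc_\nu$, where $\Bc_\nu\simeq V_\nu^*\tp V_\nu$ is spanned by the entries of $\Kc_{V_\nu}$. One has $\Bc_\nu\Bc_{\nu'}\subset\bigoplus_{\nu''\leqslant\nu+\nu'}\Bc_{\nu''}$.
\item[(b)] The invariants form a central subalgebra $\Zc$, with the basis of quantum traces $z_\nu=\mathrm{tr}_{V_\nu}\Kc_{V_\nu}$. The map $z_\nu\mapsto\mathrm{ch}\,V_\nu$ identifies $\Zc$ with $\C[T]^\Wc$. On a module of highest weight $\kappa$ it acts by evaluation at $q^{2(\kappa+\rho)}$.
\item[(c)] The action map $\Bc\to\End_\C(V_\nu)$ is surjective.
\end{itemize}
We denote by $\m_x\subset\Zc$ the maximal ideal of $x\in T$.

\subsection{The composition pairing}
For $V\in\Cc$ put
$$
\delta_V=\frac12\sum_{\al\in\Rm^+}\sum_{n\geqslant1}\dim V[n\al]\;\al.
$$
The next lemma is the separation of variables of \cite{JL1}. We recall Baumann's argument \cite{Ba}, because we need the degrees of the basis and all values of $q$.

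\begin{lemma}\label{separation}
The $\Zc$-module $\Hom(\Bc,V\tp\Bc)$ is free of rank $\dim V[0]$. It has a basis $\{b_j\}$ such that $b_j$ has entries in $\Bc_{\nu_j}$ and $\sum_j\nu_j=\delta_V$.
\end{lemma}
\begin{proof}
For $\Phi\colon Y\to Y\tp V$ put $[\Phi]=\mathrm{tr}_Y\bigl((\Phi\tp1)\Kc_Y\bigr)$. This identifies $\Hom(V_\nu,V_\nu\tp V)$ with the morphisms that have entries in $\Bc_\nu$. If $1_\nu$ is the highest vector, then $\Phi(1_\nu)=1_\nu\tp v+\dots$. The leading coefficient $v$ identifies the same space with the extremal subspace
$$
V^\nu[0]=\{v\in V[0]\;:\; e_\al^{(\nu,\al^\vee)+1}v=0,\ \al\in\Pi\}.
$$
By (\ref{RE}), $[\Phi]z_{\nu'}=[1_{V_{\nu'}}\tp\Phi]$. The component of this element in $\Bc_{\nu+\nu'}$ has the same leading coefficient $v$.

There is a basis $\{v_j\}$ of $V[0]$ such that each $V[0]\cap\ker e_\al^n$ is spanned by a part of it. Indeed, the canonical basis of an integral Weyl module is compatible with the subspaces $\sum_{k\geqslant n}f_\al^{(k)}V$, \cite[14.3.2]{Lu}; specialize it at $q$ and take the dual basis. Let $\nu_j$ be the least $\nu$ such that $v_j\in V^\nu[0]$, and let $b_j$ be the corresponding morphism. By triangularity, the products $b_jz_\nu$ form a linear basis. Finally, for $\al\in\Pi$,
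$$
\sum_j(\nu_j,\al^\vee)=\sum_{n\geqslant1}\mathrm{rk}\bigl(e_\al^n|_{V[0]}\bigr)=\sum_{n\geqslant1}\dim V[n\al]=(\delta_V,\al^\vee).
$$
The last equality holds because the reflection in $\al$ permutes the other positive roots.
\end{proof}

By duality, the lemma applies to all $\Hom(V\tp\Bc,W\tp\Bc)$. Let $\Gamma_V\in\C[T]^\Wc$ be the determinant of the composition pairing
$$
\Hom(V\tp\Bc,\Bc)\times\Hom(\Bc,V\tp\Bc)\to\Zc .
$$
It is defined up to a non-zero constant.

\begin{lemma}\label{quantum}
i) $\Gamma_V\neq0$, and all weights of $\Gamma_V$ are $\leqslant2\delta_V$.

ii) The endomorphism $\Theta_V=\theta_V\Kc_V$ of $V\tp\Bc$ satisfies $\prod_\mu(\Theta_V-q^{|\mu|^2}x^\mu)=0$. Here $\mu$ runs over the distinct weights of $V$, and the coefficients of the polynomial are regarded as elements of $\C[T]^\Wc$.
\end{lemma}
\begin{proof}
The bound on the weights follows from (a), (b) and Lemma \ref{separation}, since $\delta_{V^*}=\delta_V$.

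Let $\nu$ be far from the walls. By (c) and a dimension count, the fiber of $\Hom(V\tp\Bc,W\tp\Bc)$ at $x=q^{2(\nu+\rho)}$ is $\Hom(V\tp V_\nu,W\tp V_\nu)$. As $V\tp V_\nu$ is completely reducible, the pairing is non-degenerate at this point. Hence $\Gamma_V\neq 0$.

On $V\tp V_\nu$ the operator $\Theta_V=\theta_{V\tp V_\nu}\theta_{V_\nu}^{-1}$ is diagonalizable, with eigenvalues $q^{|\mu|^2}x^\mu$. Such points $x$ are Zariski dense in $T$, which proves ii).
\end{proof}

\section{Induction via the cyclotomic associator}\label{Sec_ind}
We call a pair $(\hbar,y)\in\C\times\h$ admissible if
$$
1\notin\Q\hbar+(y,P_\Q).
$$
In this definition $\hbar$ may be zero. For our fixed $\hbar$, we call $\la\in\h$ admissible if $(\hbar,\hbar\la)$ is. Non-admissible $\la$ lie in a countable union of hyperplanes. The set of admissible $\la$ is stable under $\Wc$ and under translations by $P_\Q$.

Choose a $\Q$-subspace $\E\subset\C$ such that $\hbar\in\E$ and $\C=\Q\oplus\E$. Then $\h=P_\Q\oplus(\E\tp P)$. Therefore every $x\in T$ is uniquely written as
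\begin{equation}\label{jordan}
x=tq^{2\la},\qquad t\ \mbox{of finite order},\qquad \hbar\la\in\E\tp P,
\end{equation}
and this $\la$ is admissible.

From now on $t\in T$ has finite order $N$, and $K$ is its centralizer in $G$. By \cite{St}, $K$ is connected and its Weyl group $\Wc_K$ is the stabilizer of $t$ in $\Wc$. We denote its Lie algebra by $\k$ and its roots by $\Rm_K$, and set $\Rm_K^+=\Rm_K\cap\Rm^+$.

\begin{lemma}\label{linkage}
Let $\la$ be admissible, $\la'\in\la+P$, and $w\in\Wc$.

i) $w(tq^{2\la})=tq^{2\la'}$ if and only if $w\in\Wc_K$ and $w\la=\la'$.

ii) For $\al\in\Rm$ and an integer $n$, one has $(tq^{2\la})^\al=q_\al^{2n}$ if and only if $\al\in\Rm_K$ and $(\la,\al^\vee)=n$.
\end{lemma}
\begin{proof}
Take logarithms and use the fact that $\Q\hbar+\hbar(\la,P_\Q)$ meets $\Q$ only in zero.
\end{proof}

\subsection{The module category}
Let $U_\hbar(\k)$ be generated by $\k$ with the relations $\xi\eta-\eta\xi=\hbar[\xi,\eta]$. For variable $\hbar$, its center is the algebra of polynomials in $(\hbar,y)\in\C\times\h/\Wc_K$. For $\hbar\neq0$ it is isomorphic to $U(\k)$, and $y$ corresponds to the central character $\la=y/\hbar$. We use the $\rho$-shifted parametrization of central characters.

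By a $K$-algebra we mean an algebra $D$ with a rational $K$-action of finite multiplicities and an equivariant homomorphism $U_\hbar(\k)\to D$ such that $\xi d-d\xi=\hbar\,\xi\cdot d$ for $\xi\in \k$, $d\in D$. We assume that the image of the center is supported at a single admissible point $(\hbar,y)$.

Let $\Mc_D$ be the category of equivariant right $D$-modules $Y\tp D$, where $Y$ is a finite dimensional $K$-module. Its Hom spaces are finite dimensional. Each $M\in\Mc_D$ is a left $U_\hbar(\k)$-module by $\xi m=m\xi+\hbar\,\xi\cdot m$. For a $G$-module $V$ put $V\odot M=V\tp M$, and define endomorphisms
$$
X_{V,M}=\sum_a\xi_a\tp\xi^a+\frac\hbar2\,C_V\tp1,\qquad
\Theta_{V,M}=t_V\exp(2\pi iX_{V,M}).
$$
Here $\xi_a$ and $\xi^a$ are dual bases of $\k$, the operator $C_V$ is the Casimir of $\k$ on $V$, and $t_V$ is the action of $t$ on $V$. If $\hbar\neq0$, then $X_{V,M}=\frac\hbar2(C_{V\tp M}-C_M)$. Hence
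\begin{equation}\label{additive}
X_{V\tp W,M}=X_{V,W\odot M}+X_{W,M}.
\end{equation}
By Kostant's characteristic identity \cite{Ko2}, the eigenvalues of $X_{V,D}$ are among the numbers $(y,\mu)+\frac\hbar2|\mu|^2$, where $\mu$ is a weight of $V$. By (\ref{additive}), all eigenvalues of all $X_{V,M}$ lie in $\Q\hbar+(y,P_\Q)$.

Put $\zeta=e^{2\pi i/N}$ and consider the following equation in the algebra $\End(V\tp W\tp M)$:
\begin{equation}\label{KZ}
\frac{dF}{dw}=\Bigl(\frac{NX_{W,M}}{w}+\hbar\sum_{a=0}^{N-1}\frac{t_V^a\,\Omega\,t_V^{-a}}{w-\zeta^a}\Bigr)F .
\end{equation}
By admissibility, no two eigenvalues of a residue differ by a non-zero integer. So there are unique solutions on $(0,1)$ of the form
$$
F_0=h_0(w)\,w^{NX_{W,M}},\qquad F_1=h_1(w)\,(1-w)^{\hbar\Omega},
$$
where $h_j$ is holomorphic near $j$ and $h_j(j)=1$. We regard the constant $\Psi=F_1^{-1}F_0$ as an isomorphism $V\odot(W\odot M)\to(V\tp W)\odot M$. It is natural in all three arguments.

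\begin{propn}\label{module}
The associator $\Psi$ makes $\Mc_D$ a module category over $\Cc_\hbar$. The operators $\Kc_{V,M}=\theta_V^{-1}\Theta_{V,M}$ satisfy (\ref{RE}) and (\ref{moment}).
\end{propn}
\begin{proof}
The pentagon axiom is the mixed pentagon identity of \cite{E}. There it is proved for formal series in the operators $NX_{V_i,M}$ and $\hbar t_{V_i}^a\Omega_{ij}t_{V_i}^{-a}$. Multiply all these operators by a variable $u$. The two sides of the pentagon become meromorphic functions of $u$ with values in a finite dimensional algebra. They have the same Taylor series at $0$ and are regular at $1$, so they agree at $u=1$. The unit axiom is obvious.

Let us prove (\ref{moment}). Mark with a tilde the objects attached to the pair $(W,V)$, and suppress the flip. The operator $X=X_{V\tp W,M}$ commutes with all residues in (\ref{KZ}), and $w^{NX}\tilde F(1/w)$ is a solution of (\ref{KZ}) for every $\tilde F$. From $\tilde F_0$ and $\tilde F_1$ we obtain solutions on $(1,\infty)$,
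$$
F_\infty\sim w^{NX_{W,V\odot M}},\qquad F_1^+\sim(w-1)^{\hbar\Omega},\qquad F_\infty=F_1^+\tilde\Psi.
$$
Put $B_\pm=\tilde\Psi^{-1}e^{\pm\pi i\hbar\Omega}\Psi$. Continuation around $w=1$ gives $F_0=F_\infty B_-$ in the sector $0<\arg w<2\pi/N$, and $F_0=F_\infty B_+$ in the sector $-2\pi/N<\arg w<0$.

The substitution $F(w)\mapsto t_WF(\zeta w)$ takes solutions in the first sector to solutions in the second. By the asymptotics, it takes $F_0$ to $F_0\Theta_{W,M}$ and $F_\infty$ to $F_\infty\Theta_{W,V\odot M}$. Hence
$$\Theta_{W,V\odot M}=B_+\Theta_{W,M}B_-^{-1}.$$
The operators $B_+$ and $B_-^{-1}$ are $c_{V,W}$ and $c_{W,V}$ with the associators restored. This is (\ref{moment}) for $\Theta$, and therefore for $\Kc$.

Finally, $\Theta_{V\tp W,M}$ commutes with $\Psi$ and equals $\Theta_{V,W\odot M}(1_V\odot\Theta_{W,M})$ by (\ref{additive}). Multiplying by $\theta_{V\tp W}^{-1}$ and using (\ref{moment}), we get (\ref{RE}).
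\end{proof}

\subsection{Induced algebras}
Define $\Ind D=\underline{\End}(D)$. As a $G$-module it is $\mathrm{Ind}_K^GD$, because $\Hom(V,\Ind D)=\Hom_K(V,D)$. The product of $a\colon V\odot D\to D$ and $b\colon W\odot D\to D$ is
\begin{equation}\label{product}
a*b=a\circ(1_V\tp b)\circ\Psi^{-1}.
\end{equation}
Proposition \ref{module} provides a moment map $\varphi\colon\Bc\to\Ind D$. The construction is functorial in $D$.

\begin{propn}\label{morita}
The category of equivariant right $\Ind D$-modules is equivalent to the category of $K$-equivariant right $D$-modules. The equivalence commutes with the functors $V\tp(\cdot)$. It induces a bijection between invariant two-sided ideals, which preserves inclusions and products.
\end{propn}
\begin{proof}
Every $K$-module of finite dimension is a direct summand of a $G$-module. So the objects $V\tp D$ are compact projective generators of the second category. The objects $V\tp\Ind D$ play the same role in the first. The two categories of generators are equivalent as module categories, which proves the first two assertions.

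Let $\Ac$ be either algebra. A submodule $J\subset\Ac$ is a two-sided ideal if and only if $f(V\tp J)\subset J$ for all morphisms $f\colon V\tp\Ac\to\Ac$. The product $IJ$ is the sum of $f(V\tp J)$ over all $f\colon V\tp\Ac\to I$. Both descriptions are preserved by the equivalence.
\end{proof}

We will need the dependence on parameters. The coefficients of (\ref{KZ}) come from the algebra $\bigl(\End(V\tp W)\tp U_\hbar(\k)\bigr)^K$. By \cite{Ko1}, it is free of finite rank over the center of $U_\hbar(\k)$. The Taylor coefficients of $h_0$ and $h_1$ are found by inverting the operators $k-\mathrm{ad}(\mathrm{residue})$, $k\geqslant1$. Consequently $\Psi^{\pm1}$ are meromorphic functions of $(\hbar,y)$, holomorphic near every admissible point. The same is then true for the product and the moment map, on each isotypic component.

\section{Jordan decomposition}
In this section $\hbar\notin\Q$ is fixed, $U=U(\k)$, and $\m_\la$ is the maximal ideal of the center of $U$ corresponding to $\la$. We put $U_\la=U/\m_\la U$ and $x(\la)=tq^{2\la}$. Let $M(\la)$ and $L(\la)$ be the Verma and irreducible $\k$-modules with central character $\la$ and highest weight $\la-\rho_K$, where $\rho_K$ is the half-sum of $\Rm_K^+$.

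For $z\in\Zc$, the moment map of $\Ind U_\la$ sends $z$ to a scalar $\varphi_\la(z)$. It is a meromorphic function of $\la$.

\begin{lemma}\label{center}
$\varphi_\la(z)=z\bigl(x(\la)\bigr)$ for all $z\in\C[T]^\Wc$.
\end{lemma}
\begin{proof}
Put $x=x(\la)$. We may assume that $\la$ is admissible and that the numbers $q^{|\mu|^2}x^\mu$, $\mu\in P$, are pairwise distinct. The character $\varphi_\la$ of $\Zc$ is evaluation at some $x'\in T$.

The module $V\tp M(\la)$ has a Verma flag with quotients $M(\la+\mu)$. Hence $q^{|\mu|^2}x^\mu$ is an eigenvalue of $\Theta_{V,U_\la}$ for every weight $\mu$ of $V$. By Lemma \ref{quantum} ii), these numbers belong to the set $\{q^{|\mu|^2}x'^\mu\}$, where $\mu$ runs over the same weights. Counting elements, we see that the two lists coincide up to order.

Thus the function $\sum_\mu q^{|\mu|^2}x^\mu$, summed over the distinct weights of $V$, takes equal values at $x$ and $x'$. For irreducible $V$ these functions form a basis of $\C[T]^\Wc$, by triangularity. So $x'\in\Wc x$.
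\end{proof}

By \cite{Ko1}, the spaces $\Hom(V\tp U,U)$ and $\Hom(U,V\tp U)$ of equivariant $U$-linear maps are free of rank $\dim V[0]$ over the center of $U$. Let $\gamma_V(\la)$ be the determinant of their composition pairing. It is a $\Wc_K$-invariant polynomial.

\begin{lemma}\label{classical}
For $\al\in\Rm_K$ and $n\geqslant1$, the polynomial $\gamma_V$ is divisible by $\bigl((\la,\al^\vee)-n\bigr)^{\dim V[n\al]}$.
\end{lemma}
\begin{proof}
By invariance, we may take $\al$ simple in $\Rm_K^+$. Let $(\la,\al^\vee)=n$. Then $f_\al^n$ kills the highest vector of $L=L(\la)$. The value of the pairing at $\la$ is the scalar by which the composition acts on $L$, so the pairing factors through $\Hom_\k(L,V\tp L)$. Taking the leading coefficient embeds this space in $V[0]\cap\ker e_\al^n$, cf. \cite{M1}. The latter has codimension $\dim V[n\al]$ in $V[0]$. So the corank of the pairing is at least $\dim V[n\al]$ everywhere on the hyperplane.
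\end{proof}

\begin{thm}\label{main}
Let $q$ be not a root of unity, let $t\in T$ have finite order, and let $\la$ be admissible. Put $x=tq^{2\la}$. Then for every $n\geqslant1$ the moment map induces an isomorphism of $U_q(\g)$-module algebras
$$
\Bc/\m_x^n\Bc\;\simeq\;\Ind\bigl(U(\k)/\m_\la^nU(\k)\bigr).
$$
Every central character $x$ of $\Bc$ is of this form. Moreover, up to a non-zero constant,
\begin{equation}\label{det}
\Gamma_V(x)=\prod_{\al\in\Rm}\prod_{k\geqslant1}\bigl(x^\al-q_\al^{2k}\bigr)^{\dim V[k\al]} .
\end{equation}
\end{thm}
\begin{proof}
Denote the right-hand side of (\ref{det}) by $p_V$. It is $\Wc$-invariant, and its highest weight is $2\delta_V$.

The functor $V\tp\Bc\mapsto V\odot U_\la$ maps $\Hom(V\tp\Bc,\Bc)$ and $\Hom(\Bc,V\tp\Bc)$ to their classical counterparts. In bases over the centers, these maps are given by square matrices $\varphi'(\la)$ and $\varphi''(\la)$. They are meromorphic in $\la$ and holomorphic at admissible points. The functor preserves composition, so Lemma \ref{center} gives
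\begin{equation}\label{compare}
\Gamma_V\bigl(x(\la)\bigr)=\det\varphi'(\la)\,\det\varphi''(\la)\,\gamma_V(\la).
\end{equation}

Let $\la_0$ be admissible. The map $\la\mapsto x(\la)$ is a local isomorphism $\h\to T$. By Lemma \ref{linkage} ii), near $\la_0$ the function $p_V\bigl(x(\la)\bigr)$ is a unit times the product of $\bigl((\la,\al^\vee)-k\bigr)^{\dim V[k\al]}$ over those $\al\in\Rm_K$ and $k\geqslant 1$ for which $(\la_0,\al^\vee)=k$. These hyperplanes are distinct. By Lemma \ref{classical}, the ratio $\gamma_V(\la)/p_V\bigl(x(\la)\bigr)$ is holomorphic at $\la_0$. Then (\ref{compare}) shows that $\Gamma_V/p_V$ is holomorphic at $x(\la_0)$.

By (\ref{jordan}), every point of $T$ is of the form $x(\la_0)$ for a suitable $t$. So $\Gamma_V/p_V$ is a $\Wc$-invariant Laurent polynomial. By Lemma \ref{quantum} i), it is non-zero and its weights satisfy $(\mu,\rho)\leqslant0$. A $\Wc$-orbit with this property consists of zero, so the ratio is a constant. This proves (\ref{det}).

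Now (\ref{compare}) presents a non-zero constant as the product of $\det\varphi'$, $\det\varphi''$ and $\gamma_V/p_V$. All three are holomorphic at $\la_0$. Hence $\varphi'$ is invertible near $\la_0$.

By Lemma \ref{linkage} i), the stabilizer of $x(\la_0)$ in $\Wc$ equals the stabilizer of $\la_0$ in $\Wc_K$. So the map $\h/\Wc_K\to T/\Wc$ is a local isomorphism at $\la_0$, and it identifies the $n$-th infinitesimal neighborhoods of $\la_0$ and $x(\la_0)$. The restriction of $\varphi'$ to this neighborhood is the map induced by the moment map,
$$
\Hom(V,\Bc/\m_{x(\la_0)}^n\Bc)\to\Hom_K(V,U/\m_{\la_0}^nU).
$$
It is therefore bijective for every $V$.
\end{proof}

Together with Proposition \ref{morita}, the theorem gives the following.

\begin{corollary}\label{ideals}
Let $x=tq^{2\la}$ with admissible $\la$.

i) Equivariant $\Bc/\m_x^n\Bc$-modules form a category equivalent to that of $K$-equivariant $U/\m_\la^nU$-modules. The equivalence commutes with tensoring by finite dimensional modules.

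ii) The assignment $I\mapsto\Ind I$ is a bijection from the ideals of $U_\la$ to the invariant ideals of $\Bc/\m_x\Bc$. It preserves inclusions and products. The multiplicity of $V_\nu$ in the quotient by $\Ind I$ equals $\dim\Hom_K(V_\nu,U_\la/I)$.
\end{corollary}

Call an algebra in $\Cc$ equivariantly prime if any two non-zero invariant ideals have a non-zero product. Prime ideals of $U_\la$ are primitive. Therefore the equivariantly prime quotients of $\Bc/\m_x\Bc$ are classified by the primitive ideals of $U(\k)$ with central character $\la$.

\section{The case of highest weight modules}
Choose $s\in P_\Q$ with $t=\exp(2\pi is)$. Let $M_q(\la)$ and $L_q(\la)$ be the Verma and irreducible $U_q(\g)$-modules of highest weight $\la+\hbar^{-1}s-\rho$. Their central character is $x(\la)$. The decomposition $\h=P_\Q\oplus(\E\tp P)$ shows that every irreducible module of highest weight is $L_q(\la)$ for some $s$ and some admissible $\la$. By Lemma \ref{linkage}, all composition factors of $M_q(\la)$ then have the form $L_q(w\la)$ with $w\in\Wc_K$.

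Fix an admissible $\la_0$. Let $\Oc_q$ and $\Oc$ be the categories of weight modules of finite length with composition factors $L_q(\la)$ and, respectively, $L(\la)$, where $\la\in\la_0+P$. Both are stable under tensoring with finite dimensional modules.

Call $\la$ large if its real part is regular and dominant for $\g$. Then no other point of $\Wc_K\la$ is higher than $\la$. For large $\la\in\la_0+P$ it follows that $M_q(\la)$ is projective in $\Oc_q$, and that $L_q(\la)$ occurs in no other Verma module. Hence, for $\la'\in\la+P$,
\begin{equation}\label{dim}
\dim\Hom\bigl(M_q(\la),V\tp M_q(\la')\bigr)=\dim V[\la-\la'].
\end{equation}

The next statement is known for transcendental or positive $q$, \cite{JL2,VY}. We deduce it in general from (\ref{det}).

\begin{propn}\label{verma}
For large admissible $\la$, the functor $V\tp\Bc/\m_{x(\la)}\Bc\mapsto V\tp M_q(\la)$ is fully faithful.
\end{propn}
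\begin{proof}
Let $\la'$ vary near $\la$ and put $M'=M_q(\la')$. Consider the weight space of $V\tp M'$ whose weight is the highest weight of $M'$. Its singular vectors form the sum of those generalized eigenspaces of $\Zc$ whose characters are close to $x(\la)$. This follows from the Verma flag, because $\la$ is large. So the spaces $\Hom(M',V\tp M')$ form a holomorphic vector bundle of rank $\dim V[0]$. By duality, so do the spaces $\Hom(V\tp M',M')$.

We claim that the determinant of their composition pairing is divisible by $\Gamma_V\bigl(x(\la')\bigr)$. By (\ref{det}), we have to consider the hyperplanes $(\la',\al^\vee)=k$ through $\la$, where $\al\in\Rm_K^+$ and $k\geqslant1$. A very general point $\la'$ of such a hyperplane is admissible, and $\Wc_K\la'\cap(\la'+P)=\{\la',\la'-k\al\}$. Therefore $M''=M_q(\la'-k\al)$ is irreducible. The Shapovalov determinant \cite{DK} shows that $M'$ is reducible, so $M''\subset M'$.

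There is no surjection $V\tp M''\to M'$. Otherwise $M''$ would embed in $V^*\tp L_q(\la')$, whose character has smaller growth. So the subspace $\Hom(M',V\tp M'')$ lies in the kernel of the pairing. By (\ref{dim}), its dimension is $\dim V[k\al]$. This proves the claim.

As in (\ref{compare}), $\Gamma_V\bigl(x(\la')\bigr)$ is the product of this determinant and the determinants of the two maps induced by the functor. Hence both maps are bijective at $\la$. The case of arbitrary Hom spaces follows by duality.
\end{proof}

\begin{thm}\label{lattice}
For every admissible $\la_0$ and every $V\in\Cc$, the $U_q(\g)$-module $V\tp L_q(\la_0)$ and the $\k$-module $V\tp L(\la_0)$ have isomorphic lattices of submodules. A composition factor $L_q(\la')$ corresponds to $L(\la')$. In particular, one of these modules is completely reducible if and only if the other is.
\end{thm}
\begin{proof}
Let $\Sigma$ consist of $\la_0$ and the parameters of all composition factors of the two modules. For $\la'\in\Sigma$, only finitely many $\beta\in P$ satisfy $|\la'+\beta|^2=|\la'|^2$. Choose a large $\la\in\la_0+P$ such that $\la-\la'-\beta$ is dominant for all these pairs $(\la',\beta)$.

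By \cite[Theorem 3.5]{BG}, the functor $W\tp U_\la\mapsto W\tp M(\la)$ is fully faithful. Together with Theorem \ref{main} and Proposition \ref{verma}, this identifies two full subcategories of projective objects,
$$
\{W\tp M_q(\la)\}_{W\in\Cc}\subset\Oc_q,\qquad\{W\tp M(\la)\}_{W\in\Cc}\subset\Oc.
$$
The identification respects the operators $\Theta$ and the functors $V^*\tp(\cdot)$. Denote the resulting category by $\Pc$.

Restricting $\Hom(\,\cdot\,,Y)$ to $\Pc$, we get exact functors $H_q$ and $H$ from $\Oc_q$ and $\Oc$ to $\Pc$-modules. As $\Pc$ consists of projectives, each of them sends an irreducible module to zero or to a simple $\Pc$-module, and every simple $\Pc$-module arises in this way. Each of them preserves the submodule lattice of a module if it kills no composition factor.

Let $\la'\in\Sigma$ and $\nu=\la-\la'$. The value of $H_q\bigl(L_q(\la')\bigr)$ at $W$ is $\Hom\bigl(W\tp M_q(\la),L_q(\la')\bigr)$. It is non-zero for $W=V_\nu^*$, by adjunction with the highest vector of $V_\nu\tp L_q(\la')$. By the Verma flag, it vanishes unless $\nu$ is a weight of $W^*$. The same two statements hold over $\k$, for any parameter $\la''$ such that $\la-\la''$ is dominant.

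So $H_q\bigl(L_q(\la')\bigr)\simeq H\bigl(L(\la'')\bigr)$ for some $\la''=\la'+\beta$ with $\beta\in P$. The operators $\Theta$ act on the two sides by the scalars
$$
t^{\la'-\la}q^{|\la'|^2-|\la|^2}\quad\mbox{and}\quad t^{\la''-\la}q^{|\la''|^2-|\la|^2}.
$$
By admissibility, $|\la''|^2=|\la'|^2$. Hence $\nu-\beta$ is dominant. Evaluating both sides at $V_\nu^*$ and at $V_{\nu-\beta}^*$, we find that $\nu-\beta$ is a weight of $V_\nu$ and $\nu$ is a weight of $V_{\nu-\beta}$. Thus $\beta=0$.

We have shown that $H_q\bigl(L_q(\la')\bigr)\simeq H\bigl(L(\la')\bigr)\neq0$ for all $\la'\in\Sigma$. By adjunction, $H_q(V\tp Y)$ is the composition of $H_q(Y)$ with $V^*\tp(\cdot)$, and likewise for $H$. Therefore $H_q\bigl(V\tp L_q(\la_0)\bigr)\simeq H\bigl(V\tp L(\la_0)\bigr)$, and the theorem follows.
\end{proof}

Note that if $L(\la_0)$ is finite dimensional, then $V\tp L_q(\la_0)$ is completely reducible for every $V$. This holds in all types and for all $q$ that are not roots of unity. The base module of the quantum sphere $\mathbb S^{2n}$ is the case $\k=\mathfrak{so}(2n)$ and $\la_0=\rho_K$, in which $L(\la_0)$ is trivial. We thus recover the final result of \cite{M}.

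\section{Application to quantization of conjugacy classes}
The classical input is the following form of the orbit method. It is due to Losev \cite{Lo}; see \cite{LMM} for covers. The algebra $D$ is the restriction of a universal graded quantization to a line in its parameter space. The weight $\eta$ is a unipotent infinitesimal character of a Levi subalgebra. These characters are computed in \cite{LMM,MM}, and they are rational.

\begin{thm}[\cite{Lo,LMM,MM}]\label{losev}
Let $\tilde O$ be a connected finite $K$-equivariant cover of the adjoint orbit of an element of $\k$ with semi-simple part $y\in\h$. There is a $\C[\hbar]$-algebra $D$ with a rational $K$-action and an equivariant homomorphism $U_\hbar(\k)\to D$ such that $\xi d-d\xi=\hbar\,\xi\cdot d$, with the following properties.
\begin{itemize}
\item[i)] The modules $\Hom_K(Y,D)$ are free of finite rank over $\C[\hbar]$. The fiber $D_0$ is $\C[\tilde O]$, with the moment map $\tilde O\to\k$.
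\item[ii)] For $\hbar\neq0$, the fiber $D_\hbar$ is a domain, finitely generated as a $U(\k)$-module. Its central character is $y/\hbar+\eta$, where $\eta\in P_\Q$ does not depend on $\hbar$.
\item[iii)] For fixed $\hbar\neq0$, the algebra $D_\hbar$ with the map $U(\k)\to D_\hbar$ determines the cover $\tilde O$.
\end{itemize}
\end{thm}

Return to our fixed $\hbar\notin\Q$ and the subspace $\E\ni\hbar$. We denote the variable deformation parameter by $\hbar'$.

\begin{thm}\label{orbit}
Let $q$ be not a root of unity. Let $C\subset G$ be any conjugacy class and $\tilde C\to C$ any connected finite $G$-equivariant cover, for instance $\tilde C=C$. Then the $G$-module $\C[\tilde C]$ carries a family of products and moment maps, which make it an algebra $\Ac_{\hbar'}$ in $\Cc_{\hbar'}$. The family is meromorphic in $\hbar'\in\C$ on each isotypic component, it is regular at $0$ and at $\hbar$, and it has the following properties.
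\begin{itemize}
\item[i)] $\Ac_0$ is the commutative algebra $\C[\tilde C]$, and its moment map is the pull-back along $\tilde C\to G$. The Taylor expansion at $0$ is an equivariant quantization of the Semenov-Tian-Shansky bracket on $\tilde C$.
\item[ii)] The $U_q(\g)$-module algebra $\Ac_\hbar$ has the multiplicities of $\C[\tilde C]$. It is finitely generated as a $\Bc$-module, has a central character, and is equivariantly prime.
\item[iii)] For all $\hbar'$ outside a countable set, the module algebra corresponding to $\Ac_{\hbar'}$ has no zero divisors.
\item[iv)] For fixed $\E$, the algebra $\Ac_\hbar$ with its moment map determines $C$ and $\tilde C$.
\end{itemize}
\end{thm}
\begin{proof}
Take $g\in C$ with semi-simple part $g_s\in T$. As in (\ref{jordan}), write $g_s=t\exp(2\pi iy)$, where $t$ has finite order and $y\in\E\tp P$. A root is trivial on $g_s$ if and only if it belongs to $\Rm_K$ and vanishes on $y$. Since both centralizers are connected, $Z_G(g_s)=Z_K(y)$. Hence $g=t\exp\bigl(2\pi i(y+e)\bigr)$ with a nilpotent $e\in\k$ commuting with $y$, and $Z_G(g)=Z_K(y+e)$. So $\tilde C=G\times_K\tilde O$ for a cover $\tilde O$ of the orbit of $y+e$, and $\C[\tilde C]=\mathrm{Ind}_K^G\C[\tilde O]$.

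Let $D$ be given by Theorem \ref{losev}. The center of $U_{\hbar'}(\k)$ acts on $D_{\hbar'}$ through the point $(\hbar',y+\hbar'\eta)$. As $\eta$ is rational, this point is admissible if and only if $1\notin\Q\hbar'+(y,P_\Q)$. That holds for $\hbar'=0$, for $\hbar'=\hbar$, and outside a countable set. Put $\Ac_{\hbar'}=\Ind D_{\hbar'}$. By Theorem \ref{losev} i), the underlying $G$-module is $\C[\tilde C]$. The meromorphic dependence was established in Section \ref{Sec_ind}.

i) At $\hbar'=0$, equation (\ref{KZ}) reads $F'=NX_{W,M}F/w$. So $\Psi=1$, and (\ref{product}) is the pointwise product. The operator $X_{V,D_0}$ is the function on $\tilde O$ whose value over $\xi\in\k$ is the action of $\xi$ on $V$. Thus $\Kc_V$ is the equivariant function on $G\times_K\tilde O$ whose value over $\xi$ is $t\exp(2\pi i\xi)$. This is the map $\tilde C\to G$.

By Drinfeld's theorem \cite{D}, the Taylor expansion is a module algebra over the formal quantum group. It receives a homomorphism from the formal version of $\Bc$, which quantizes the Semenov-Tian-Shansky bracket on $G$. So $\tilde C\to G$ is a Poisson map. This determines the bracket on $\tilde C$, since the cover is unramified.

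ii) Put $\la=y/\hbar+\eta$. By Theorem \ref{main}, the moment map is obtained by applying induction to $U_\la\to D_\hbar$. In particular, the central character is $g_sq^{2\eta}$. There is a surjection $V\tp U_\la\to D_\hbar$ of equivariant modules. By Corollary \ref{ideals}, it gives a surjection $V\tp\Bc\to\Ac_\hbar$. As $D_\hbar$ is a domain, $\Ac_\hbar$ is equivariantly prime by Proposition \ref{morita}.

iii) Suppose that $ab=0$ with non-zero $a$ and $b$. Passing to leading terms, we may take them to be weight vectors. For $\al\in\Pi$, let $k$ and $l$ be maximal with $e_\al^ka\neq0$ and $e_\al^lb\neq0$. Then $e_\al^{k+l}(ab)$ is a non-zero multiple of $(e_\al^ka)(e_\al^lb)$, so this product also vanishes. Repeating this step, we arrive at two singular vectors with zero product.

It is therefore enough to consider the bilinear maps
$$
\Hom(V_\nu,\Ac_{\hbar'})\times\Hom(V_{\nu'},\Ac_{\hbar'})\to\Hom(V_{\nu+\nu'},\Ac_{\hbar'}),
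$$
given by the product and the embedding $V_{\nu+\nu'}\to V_\nu\tp V_{\nu'}$. These are maps of fixed finite dimensional spaces, meromorphic in $\hbar'$. Vanishing on a pair of non-zero vectors is a Zariski closed condition on a bilinear map. It fails at $\hbar'=0$, because $\tilde C$ is irreducible. So it holds only for countably many $\hbar'$, for each of the countably many pairs $(\nu,\nu')$.

iv) Suppose that two covers give algebras that are isomorphic over $\Bc$. Their central characters coincide. By the uniqueness in (\ref{jordan}), after conjugation they have the same $t$ and $\la$. By Corollary \ref{ideals} i), the isomorphism is induced by an isomorphism $\phi\colon D_\hbar\to D'_\hbar$ of equivariant right $U_\la$-modules with $\phi(1)=1$.

Formula (\ref{product}) obtains $a*b$ from the ordinary product by an invertible operation, which involves only operators on $V\tp W$ and right multiplication by elements of $U_\la$. This operation commutes with $\phi$. Hence $\phi$ is an algebra isomorphism, and Theorem \ref{losev} iii) completes the proof.
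\end{proof}

By Proposition \ref{morita}, equivariant modules over the quantum class $\Ac_\hbar$ are the same as $K$-equivariant modules over $D_\hbar$. The projective ones are its quantum vector bundles. By Corollary \ref{ideals}, $\Ac_\hbar$ is a quotient of the reflection equation algebra exactly when $D_\hbar$ is a quotient of $U(\k)$.

\end{document}
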